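\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}

\begin{document}

\begin{abstract}
The Lyapunov exponent of a smooth $\SL$-cocycle can be discontinuous because long products can cancel. We prove that these cancellations are negligible for almost every smooth system, even when the cocycle is the derivative of its base map. After composition with one small random $C^\infty$ diffeomorphism, the metric entropy of area-preserving maps of $\T^2$ is almost surely continuous along any given finite-parameter family, and the standard family has entropy at least $\log k$ for all large $k$. For perturbations of any finite smoothness, the entropy of every map is stable in probability. We also prove that the exponent of quasiperiodic Schr\"odinger cocycles is jointly continuous in frequency and energy for almost every smooth potential, confirming a prediction of Liang, Tao and You.
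\end{abstract}

\title{Continuity of Lyapunov exponent for typical cocycles and area-preserving maps: Smoothness vs Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

Let $T$ preserve a probability measure on a space $X$, let $A:X\to\SL$ be bounded and measurable, and put $A^n(x)=A(T^{n-1}x)\cdots A(x)$. The Lyapunov exponent (LE) of the cocycle $(T,A)$ is
$$L=\lim_{n\to\infty}L_n=\inf_nL_n,\qquad L_n=\frac1n\int_X\log\|A^n(x)\|\,dx .$$
We study two classes of cocycles. The first consists of the Schr\"odinger cocycles $(\alpha,S_{E,v})$, where $Tx=x+\alpha$ on $\T^d=\R^d/\Z^d$ and $S_{E,v}=\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$. The second consists of the derivative cocycles $(F,DF)$, where $F$ is a $C^2$ diffeomorphism of $\T^2$ with $\det DF=1$. We call such an $F$ \emph{conservative} and write $L(F)$ for its exponent. By Pesin's formula \cite{P}, $L(F)$ is the metric entropy of $F$ with respect to area. The two classes are linked by the standard map
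$$f_k(x,y)=(2x-y+k\sin2\pi x,\ x),$$
whose derivative is a Schr\"odinger cocycle over a base that depends on the potential.

For one-frequency analytic potentials, Bourgain and Jitomirskaya \cite{BJ} proved that the LE is jointly continuous in energy and irrational frequency. Under arithmetic conditions, continuity persists in the Gevrey classes $G^s$ with $s<2$ \cite{K,CGYZ,W}. It fails in $C^\infty$ \cite{WY} and in $G^s$ with $s>2$ \cite{GWYZ,LTY}. Xu and Zhang \cite{XZ} recently showed that it can fail as a function of $E$ alone. Liang, Tao and You nevertheless expect continuity in $E$ for typical smooth potentials \cite[Problem 4]{LTY}. This is known at large coupling for special classes, such as the cosine-type potentials of \cite{WZ}.

For derivative cocycles the same instability is a basic obstacle to proving positive entropy. By the Bochi--Ma\~n\'e theorem \cite{Bo}, a $C^1$-generic area-preserving map is Anosov or has zero exponent. Sinai conjectured that $L(f_k)>0$ for a set of $k$ of positive measure \cite{Si}, while Duarte \cite{Du} found many elliptic islands for a residual set of large $k$. Berger and Turaev \cite{BT} showed that a map with an elliptic fixed point can be $C^\infty$-approximated by maps of positive entropy. Their perturbations are specially constructed. Blumenthal, Xue and Young \cite{BXY} obtained large exponents for $f_k$ when independent noise is added at every step.

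In this paper the perturbation is chosen at random \emph{once}, and the resulting deterministic system is then iterated. We use the following notions.

\begin{definition}\label{def.main}
Let $r\ge2$ be an integer or $r=\infty$.
\begin{itemize}
\item The random function $w$ on $\T^d$ is
$$w(x)=\sum_{\nu\in\Z^d}a(|\nu|)\,\xi_\nu\,(\cos2\pi\nu\cdot x+\sin2\pi\nu\cdot x),$$
where the $\xi_\nu$ are independent standard Gaussians. We take $a(t)=(2+t)^{-r-d-2}$ if $r<\infty$ and $a(t)=(3+t)^{-\log\log(3+t)}$ if $r=\infty$. Almost surely $w\in C^{r+1}$.
\item A function $W$ on $\T^2$ is \emph{admissible} if its derivatives of orders $1,2,3$ have norm at most $1/100$. With $X_W=(-\partial_2W,\partial_1W)$, it generates the diffeomorphism
$$g_W\big(\zeta-\tfrac12X_W(\zeta)\big)=\zeta+\tfrac12X_W(\zeta).$$
\item A family of conservative maps is \emph{thin} if it is bounded in $C^2$ and, for some $A$ and all small $\eta$, it is covered by $\exp(|\log\eta|^A)$ balls of $C^1$-radius $\eta$. A family of potentials is thin if it is bounded in a H\"older space and has such coverings in the uniform norm.
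\end{itemize}
\end{definition}

The maps $\zeta\mapsto\zeta\pm\frac12X_W(\zeta)$ have the same Jacobian, so $g_W$ is conservative. It is $C^r$ when $W$ is $C^{r+1}$. The probability that $\eps w$ is admissible tends to $1$ as $\eps\to0$. Smooth families with parameter in a compact cube are thin. So are bounded subsets of Gevrey Banach spaces, as one sees by truncating Fourier series.

\begin{theorem}\label{thm.cont}
Let $2\le r\le\infty$ and $0<\eps\le1$, and let $\cK$ be a thin family of conservative maps. For almost every $w$ such that $\eps w$ is admissible, the function $f\mapsto L(f\circ g_{\eps w})$ is continuous on $\cK$ in the $C^1$ topology.
\end{theorem}

\begin{theorem}\label{thm.standard}
Let $2\le r\le\infty$ and $0<\eps\le1$. For almost every $w$ such that $\eps w$ is admissible, there is $k_0$ such that
$$L(f_k\circ g_{\eps w})\ge\log k\qquad\text{for all real }k\ge k_0 .$$
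\end{theorem}

Thus the conclusion of Sinai's conjecture holds, for all large parameters, for almost every small $C^\infty$ perturbation of the standard family. The pointwise exponent is at most $\log k+C$, so it is positive on a set of area at least $1-C/\log k$. We make no claim about the unperturbed family.

The next theorem says that the entropy is continuous in probability at \emph{every} map.

\begin{theorem}\label{thm.stable}
Let $2\le r<\infty$. For every conservative $f$, we have $L(f\circ g_{\eps w})\to L(f)$ in probability as $\eps\to0$.
\end{theorem}

In particular, positive entropy survives most small perturbations. Combining this with the result of \cite{BT} recalled above gives the following.

\begin{corollary}
Let $2\le r<\infty$, and let $f$ be a conservative $C^r$ map with an elliptic fixed point. Every $C^r$ neighborhood of $f$ contains a map $f'$ such that $L(f'\circ g_{\eps w})>0$ with probability tending to $1$ as $\eps\to0$.
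\end{corollary}

A simple case of the same method answers the question of Liang, Tao and You, with no condition on the frequency or the coupling.

\begin{theorem}\label{thm.schr}
Let $d\ge1$ and $2\le r\le\infty$, and let $\cK$ be a thin family of potentials on $\T^d$. Almost surely, $(\alpha,v,E)\mapsto L(\alpha,S_{E,v+w})$ is continuous on $\T^d\times\cK\times\R$.
\end{theorem}

Taking $\cK$ to be a point, we see that joint continuity in $(\alpha,E)$ is prevalent in $C^r(\T^d)$ in the sense of \cite{HSY}. Taking Gevrey balls, we see that the discontinuities of \cite{GWYZ,LTY} disappear on almost every translate $w+G^s$.

Let us explain the proof. The examples of \cite{WY,LTY} arrange that a vector expands for a long time and then contracts for a long time. We call this pattern a \emph{tent}. The drop $L_{n/2}-L_n$ is controlled by the heights of tents, and we show that these drops are uniformly summable over dyadic $n$.

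A random rotation at the top of a tent destroys it. For independent noise this idea goes back to Young \cite{Y} and Ledrappier--Young \cite{LY}. Random variations of a fixed quasiperiodic potential were used by Chan \cite{Ch} and Chulaevsky--Sodin \cite{CS}, and our Lemma \ref{lem.gauss} plays the role of the local non-determinism in \cite{CS}. For a diffeomorphism, however, the rotation must leave the rest of the orbit in place. We therefore need a point high on the tent to which the orbit does not return closely. Close returns are also the main difficulty in the work of Kaloshin and Hunt \cite{KH} on prevalent diffeomorphisms.

The main new step is to find such a point, and it combines three facts. First, the first return to a small ball rarely lands in a much smaller ball. Hence one close return forces many somewhat less close returns. Second, a stretch of orbit with steady expansion rarely returns close to itself. Third, a tent that is extremal for height against duration contains a stretch of steady expansion, but it has no room for many copies of that stretch. To pass from one map to a family, we test exponentially many points at once, which makes the probability of failure doubly exponentially small.

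The following questions are left open.

\smallskip\noindent
Problem 1. \emph{Do Theorems \ref{thm.cont} and \ref{thm.standard} hold for Gevrey or analytic perturbations?}

\smallskip\noindent
Problem 2. \emph{Does Theorem \ref{thm.stable} hold for $r=\infty$, and does it hold in higher dimensions?}
\smallskip

Section 2 relates cancellation to tents, and Section 3 contains deterministic estimates on close returns. In Section 4 we deduce Theorems \ref{thm.cont}--\ref{thm.stable} from two propositions, which are proved in Sections 5 and 6. Section 7 treats Schr\"odinger cocycles.

\section{Norms and tents of products of $\SL$-matrices}

In this section, we bound the cancellation in a product by the height of a tent.

Throughout the paper $n$ is large, $1\le\Lambda\le\log^2n$ and $\theta=\Lambda+\log(n+2)$. A \emph{scale} is a number $u\ge n^{1/4}$. Every scale satisfies
\begin{equation}\label{conv}
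\theta\le u/100,\qquad 40ne^{2\Lambda}\le e^u .
\end{equation}
Time intervals consist of integers, and $|[l,i]|=i-l$. Two intervals are \emph{non-overlapping} if they share at most an endpoint.

Consider matrices $A_s\in\SL$ with $\|A_s\|\le e^\Lambda$. For $l\le i$ put
$$A_{l,i}=A_{i-1}\cdots A_l,\qquad D(l,i)=D(i,l)=\log\|A_{l,i}\|.$$
Since $\|A^{-1}\|=\|A\|$ in $\SL$, the function $D$ satisfies the triangle inequality.

\begin{definition}
A \emph{height function} is a function $H(s)=\log|v_s|$, where $v_{s+1}=A_sv_s\ne0$. The \emph{tent height} of an interval $J$ is
$$\tau(J)=\max\ \min\{H(t)-H(l),\,H(t)-H(i)\},$$
where the maximum is over all height functions $H$ and all $l\le t\le i$ in $J$.
\end{definition}

Adding a constant to a height function gives another one. Also $|H(s+1)-H(s)|\le\Lambda$, so $\tau(J)\le\Lambda|J|$.

\begin{lemma}\label{lem.norm}
For every height function $H$ and all $l\le i\le l+n$,
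$$|H(i)-H(l)|\le D(l,i)\le H(l)+H(i)-2\min_{[l,i]}H+\theta .$$
\end{lemma}

\begin{proof}
The first inequality is clear. Put $r_s=|v_s|$, and use positively oriented orthonormal frames with first vector $v_s/r_s$. Then $A_s$ is upper triangular, with diagonal $(r_{s+1}/r_s,\,r_s/r_{s+1})$ and an off-diagonal entry $b_s$ with $|b_s|\le e^\Lambda$. So $A_{l,i}$ has diagonal $(r_i/r_l,\,r_l/r_i)$ and off-diagonal entry $r_lr_i\sum_{s=l}^{i-1}b_s/(r_sr_{s+1})$. The second inequality follows.
\end{proof}

\begin{lemma}\label{lem.cancel}
For $0\le t\le n$, we have $D(0,t)+D(t,n)-D(0,n)\le2\tau([0,n])+\theta$.
\end{lemma}

\begin{proof}
Call the left side $\Delta$, and choose $H$ with $H(0)=0$ and $H(t)=D(0,t)$. The triangle inequality gives $\Delta\le2(H(t)-H(0))$. Lemma \ref{lem.norm} on $[t,n]$ and the bound $D(0,n)\ge H(n)$ give $\Delta\le2(H(t)-\min_{[t,n]}H)+\theta$.
\end{proof}

For Theorem \ref{thm.stable} we also use the avalanche principle of Goldstein and Schlag.

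\begin{lemma}[\cite{GS}]\label{lem.ap}
Let $B_1,\dots,B_N\in\SL$ and $\Delta_j=\log\|B_{j+1}\|+\log\|B_j\|-\log\|B_{j+1}B_j\|$. If $\min\|B_j\|\ge\Gamma>N$ and $\max\Delta_j<\frac12\log\Gamma$, then
$$\Big|\log\|B_N\cdots B_1\|-\sum_{j=1}^N\log\|B_j\|+\sum_{j=1}^{N-1}\Delta_j\Big|\le CN/\Gamma .$$
\end{lemma}

\section{Estimates of close returns}

In this section, we define three kinds of exceptional points and show that one kind is rare for every map.

Let $\cD(\Lambda)$ be the set of conservative $F$ with $\|DF\|,\|D^2F\|\le e^\Lambda$. Given $F\in\cD(\Lambda)$ and $z\in\T^2$, write $z_s=F^sz$ and use the notation of Section 2 with $A_s=DF(z_s)$. Distance on the torus is written $|z-z'|$. For a second point $z'$, Taylor's formula for a lift of $F$ shows that $\delta_i=z'_i-z_i$ satisfies
\begin{equation}\label{taylor}
\delta_i=A_{0,i}\delta_0+\sum_{l<i}A_{l+1,i}Q_l,\qquad |Q_l|\le e^\Lambda|\delta_l|^2 .
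\end{equation}

\begin{lemma}\label{lem.shadow}
Let $V$ be a scale and $j\le n$. Suppose that $D(l,i)\le V$ for all $l,i\in[0,j]$ along the orbit of $z$. If $|z'-z|\le e^{-4V}$, then for $0\le i\le j$,
$$|z'_i-z_i|\le2e^V|z'-z|,\qquad \|DF^i(z')-DF^i(z)\|\le1 .$$
\end{lemma}

\begin{proof}
We use induction on $i$. By \eqref{taylor} and \eqref{conv},
$$|\delta_i|\le e^V|\delta_0|+4ne^{\Lambda+3V}|\delta_0|^2\le2e^V|\delta_0|.$$
Next, $DF^i(z')-DF^i(z)=\sum_{l<i}A_{l+1,i}\,(DF(z'_l)-DF(z_l))\,DF^l(z')$. This has norm at most $4ne^{\Lambda+3V}|\delta_0|\le1$.
\end{proof}

\begin{definition}\label{def.exc}
Fix a number $m\ge2$, and let $u$ be a scale. We say that $z$ is
\begin{itemize}
\item \emph{$u$-returning} if for some $1\le i\le n$ we have $|z_i-z|\le e^{-mu}$, while $|z_s-z|\ge e^{-u}$ for $0<s<i$;
\item \emph{$u$-tangent} if for some $-n\le l<0<i\le n$ and some height function we have $H(l),H(i)\le H(0)-mu$, while $|z_s-z|\ge e^{-u}$ for $s\in[l,i]\setminus\{0\}$;
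\item \emph{$u$-closing} if for some $1\le j\le n$ we have $|z_j-z|\le e^{-5u}$ and $D(0,j)\ge3$, and the numbers $\varphi_i=D(0,j)-D(0,i)$ satisfy
\begin{equation}\label{steady}
D(l,i)\le2\varphi_l-\varphi_i+u,\qquad 0\le l\le i\le j .
\end{equation}
\end{itemize}
\end{definition}

Condition \eqref{steady} expresses steady expansion up to time $j$, in the spirit of hyperbolic times.

\begin{lemma}\label{lem.closing}
For every $F\in\cD(\Lambda)$, the set of $u$-closing points has area at most $e^{-u}$.
\end{lemma}

\begin{proof}
Fix $j$ and a coordinate unit vector $\mathbf e$. Let $Z$ be the closed set of points that are $u$-closing with this $j$ and satisfy $|A_{0,j}\mathbf e|\ge0.7\|A_{0,j}\|$. Every $u$-closing point lies in one of these $2n$ sets.

Take $z\in Z$, and let $z'=z+\sigma e^{-D(0,j)}\mathbf e$ with $|\sigma|\le e^{-2u}$. We claim that
$$|\delta_i-A_{0,i}\delta_0|\le\tfrac1{10}|\sigma|e^{-\varphi_i},\qquad 0\le i\le j .$$
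We have $|A_{0,l}\delta_0|\le|\sigma|e^{-\varphi_l}$, so the claim for $l<i$ gives $|\delta_l|\le2|\sigma|e^{-\varphi_l}$. By \eqref{steady}, $\|A_{l+1,i}\|\le e^{\Lambda+u+2\varphi_l-\varphi_i}$. The sum in \eqref{taylor} is therefore at most $4ne^{2\Lambda+u}\sigma^2e^{-\varphi_i}$, and the claim follows from \eqref{conv}.

Since $\varphi_j=0$ and $|\delta_0|\le e^{-3}|\sigma|$, we get $|\sigma|/2\le|\delta_j-\delta_0|\le2|\sigma|$. If also $z'\in Z$, then $\delta_j-\delta_0$ is within $2e^{-5u}$ of $\Z^2$, and so $|\sigma|\le4e^{-5u}$.

Thus every point of $Z$ is the center of a segment parallel to $\mathbf e$ in which $Z$ has relative length at most $4e^{-3u}$. On each circle parallel to $\mathbf e$, cover $Z$ by finitely many such segments with multiplicity at most two. Fubini's theorem gives $\Leb(Z)\le8e^{-3u}$.
\end{proof}

\section{Proof of Theorems \ref{thm.cont}--\ref{thm.stable}: Continuity and positivity of LE}

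In this section, we prove the theorems on conservative maps from one probabilistic and one deterministic proposition. We use the following settings.
\begin{itemize}
\item The number $m$ is a large constant depending on $r$ and $d$ if $r<\infty$, and $m=\log^2n$ if $r=\infty$.
\item The exponent $\gamma$ is $(\log m)^{-603}$.
\item The lowest scale $U$ satisfies $n^{1/4}\le U\le n$, and $n\ge n_0(r)$.
\end{itemize}
If $W$ is admissible, then $\|Dg_W-I\|\le1/50$ and $\|D^2g_W\|\le1$. Hence $f\in\cD(\Lambda-2)$ implies $f\circ g_W\in\cD(\Lambda)$.

\begin{prop}\label{prop.random}
Let $f\in\cD(\Lambda-2)$, $e^{-U}\le\eps\le1$ and $U\le u\le n\Lambda$. Let $\mathcal E_u$ be the set of points that are $u$-returning or $u$-tangent for $F=f\circ g_{\eps w}$. Then
$$\mathbb P\big(\eps w\text{ is admissible and }\Leb(\mathcal E_u)>e^{-u}\big)\le\exp(-e^{u/2}).$$
\end{prop}

\begin{prop}\label{prop.tent}
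Let $F\in\cD(\Lambda)$. Suppose that none of $z_0,\dots,z_n$ is $u$-returning, $u$-tangent or $u$-closing for any integer $u\in[U,n\Lambda]$. Then
$$\tau([0,n])\le2\Lambda n\,(U/n)^{\gamma/2}.$$
\end{prop}

\begin{corollary}\label{cor.drop}
Let $n$ be even, $f\in\cD(\Lambda-2)$ and $e^{-U}\le\eps\le1$. Outside an event of probability $2\exp(-e^{U/2})$, if $\eps w$ is admissible, then $F=f\circ g_{\eps w}$ satisfies
$$L_{n/2}(F)-L_n(F)\le5\Lambda(U/n)^{\gamma/2}.$$
\end{corollary}

\begin{proof}
Exclude the events of Proposition \ref{prop.random} for all integers $u\in[U,n\Lambda]$. By Lemma \ref{lem.closing} and invariance of area, Proposition \ref{prop.tent} then applies to all $z$ outside a set of area $Cne^{-U}$. The integral of $D(0,n/2)+D(n/2,n)-D(0,n)$ equals $n(L_{n/2}-L_n)$. Bound the integrand by Lemma \ref{lem.cancel} on the good set and by $n\Lambda$ on the rest.
\end{proof}

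We also need a crude perturbation bound. Let $F,F'\in\cD(\Lambda)$, and follow the orbits of the same point under both maps. Telescoping gives
\begin{equation}\label{crude}
\|A_{l,i}-A'_{l,i}\|\le e^{4\Lambda n}d_{C^1}(F,F'),\qquad 0\le l\le i\le n .
\end{equation}
As these matrices have norm at least $1$, the same bound holds for $|L_j(F)-L_j(F')|$ when $j\le n$.

\subsection{Continuity in thin families}
Take $n$ to be a power of $2$ and $U=n^{1/4}$. For large $n$ and every $r$, we have $e^{-U}\le\eps$ and $10\Lambda(U/n)^{\gamma/2}\le e^{-\sqrt{\log n}}$.

Fix $\Lambda$ with $\cK\subset\cD(\Lambda-2)$. The family $\cK$ has an $e^{-5\Lambda n}$-net with at most $\exp(Cn^A)$ points. Apply Corollary \ref{cor.drop} at each point of the net. The total probability of failure is summable in $n$. By the Borel--Cantelli lemma and \eqref{crude}, for almost every $w$ with $\eps w$ admissible and all large dyadic $n$,
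\begin{equation}\label{drop}
L_{n/2}(f\circ g_{\eps w})-L_n(f\circ g_{\eps w})\le e^{-\sqrt{\log n}}\qquad\text{for all }f\in\cK .
\end{equation}
The right side is summable over dyadic $n$. So $f\mapsto L(f\circ g_{\eps w})$ is a uniform limit of continuous functions on $\cK$. This proves Theorem \ref{thm.cont}.

\subsection{The standard family}
Repeat the preceding argument, using at step $n$ the family $\{f_k:1\le k\le n^4\}$ and $\Lambda=5\log n$. The net has at most $\exp(Cn\log n)$ points, so \eqref{drop} holds for these families. Given a large $k$, put $F=f_k\circ g_{\eps w}$ and choose a dyadic $n\in[k^{1/4},2k^{1/4}]$. Summing \eqref{drop} over the later steps gives $L(F)\ge L_n(F)-o(1)$ as $k\to\infty$.

Let $b(z)=2+2\pi k\cos2\pi x$, where $x$ is the first coordinate of $g_{\eps w}(z)$. Then
$$DF(z)=\begin{pmatrix}b(z)&-1\\1&0\end{pmatrix}Dg_{\eps w}(z).$$
If $|b(z)|\ge3$, this matrix preserves the cone $|v_2|\le|v_1|$ and multiplies $|v_1|$ by at least $|b(z)|/2$ there. The set $\{|b|<3\}$ has area at most $C/k$. Hence the first $n$ iterates of $z$ avoid it for all $z$ outside a set of area $Cn/k$. Therefore
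$$L_n(F)\ge\int\log^+\frac{|b|}2-\frac{Cn\log k}k\ge\log\frac{\pi k}2-o(1),$$
where we used $\int\log|b|=\log\pi k$. This proves Theorem \ref{thm.standard}.

\subsection{Stability in probability}
Now $r<\infty$, so $m$ and $\gamma$ are constants. Fix $\Lambda$ with $f\in\cD(\Lambda-2)$. With probability tending to $1$, the function $\eps w$ is admissible and $F=f\circ g_{\eps w}$ satisfies $d_{C^1}(F,f)\le\eps^{1/2}$. We work on this event. Since $L=\inf L_n$, we have $L(F)\le L(f)+o(1)$.

Put $\ell=\lfloor|\log\eps|/(20\Lambda)\rfloor$ and fix an integer $N\ge40\Lambda$. Apply Corollary \ref{cor.drop} with $n=2^jN\ell$ for all $j\ge1$, and with $U=\max\{n^{1/4},|\log\eps|\}$. With probability tending to $1$,
\begin{equation}\label{tail}
L(F)\ge L_{N\ell}(F)-CN^{-\gamma/2}-o(1),
\end{equation}
where $C$ depends only on $\Lambda$ and $r$. It remains to show that $L_{N\ell}(F)\ge L(f)-o(1)$ for fixed $N$.

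Fix $\eta>0$. By Kingman's theorem for $f$, the three numbers $D(0,\ell)$, $D(\ell,2\ell)$ and $\frac12D(0,2\ell)$ differ by at most $\eta\ell/2$, outside a set of area $o(1)$. By \eqref{crude}, replacing $f$ by $F$ changes them by $o(1)$. Since $F$ preserves area, for all $z$ outside a set of area $o(1)$ the three numbers for $F$ differ by at most $\eta\ell$ at each of the points $z_{j\ell}$, $0\le j<N$.

For such $z$, put $d_j=D(j\ell,(j+1)\ell)$ for $0\le j<N$. If some $d_j<5\eta\ell$, then all $d_j\le(N+5)\eta\ell$. Otherwise Lemma \ref{lem.ap} applies, with $\Delta_j\le2\eta\ell$. In both cases $D(0,N\ell)\ge\sum_jd_j-CN^2\eta\ell$. Integrating, and using \eqref{crude} once more,
$$L_{N\ell}(F)\ge L_\ell(F)-CN\eta-o(1)\ge L(f)-CN\eta-o(1).$$
Let $\eps\to0$, then $\eta\to0$, and finally $N\to\infty$ in \eqref{tail}. This proves Theorem \ref{thm.stable}.

\section{Proof of Proposition \ref{prop.random}.}

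In this section, we vary the map independently near many points at once.

\subsection{Preparation lemmas}
For a real function $\phi$ on $\T^d$, put $\|\phi\|_a^2=\sum_\nu a(|\nu|)^{-2}|\hat\phi(\nu)|^2$.

\begin{lemma}\label{lem.gauss}
Let $\phi_1,\dots,\phi_N$ be linearly independent smooth functions with $\|\phi_j\|_a\le\Gamma$. Then $\eps w=w'+\sum_jt_j\phi_j$, where $t\in\R^N$ is independent of $w'$ and has density at most $(\Gamma/\eps)^N$.
\end{lemma}

\begin{proof}
The function $\phi_j$ is obtained from the series for $\eps w$ by replacing $\xi$ with a vector $c_j\in\ell^2$ of norm $\|\phi_j\|_a/\eps$. Decompose $\xi$ orthogonally as $\xi'+\sum t_jc_j$. Then $t$ is Gaussian and independent of $\xi'$, and its covariance is the inverse of the Gram matrix $G$ of the $c_j$. Its density is at most $\sqrt{\det G}\le\prod|c_j|$.
\end{proof}

Fix an even smooth probability density $\chi$, supported in the unit ball of $\R^d$, with $|\hat\chi(y)|\le Ce^{-|y|^{1/2}}$. Let $\chi_\rho$ be its rescaling to a probability density on the ball of radius $\rho/100$.

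\begin{lemma}\label{lem.bump}
Let $\rho=e^{-u}$, where $u\le n\Lambda$ is a scale. If $|\psi|\le1$, then $\|\psi*\chi_\rho\|_a\le\rho^{-m/10}$.
\end{lemma}

\begin{proof}
We have $\|\psi*\chi_\rho\|_a^2\le C\sum_\nu a(|\nu|)^{-2}e^{-|\rho\nu|^{1/2}/5}$. The terms with $|\nu|>\rho^{-2}$ have a bounded sum, because $\rho|\nu|\ge|\nu|^{1/2}$ there. The others contribute at most $C\rho^{-2d}a(\rho^{-2})^{-2}$. So the norm is at most $\rho^{-C(r,d)}$ if $r<\infty$, and at most $\rho^{-C\log u}$ if $r=\infty$. The lemma follows from the choice of $m$.
\end{proof}

\subsection{Reduction to finitely many points}
Put $\rho=e^{-u}$, $\kappa=e^{-mu}$ and $K=\lceil e^{u/2}\rceil$. Call $(z^1,\dots,z^K)$ \emph{separated} if $|F^sz^j-z^{j'}|\ge\rho$ whenever $j\ne j'$ and $|s|\le n$.

Since $F$ preserves area, fewer than $K$ given points exclude a set of area at most $CKn\rho^2\le\rho/2$ for the next point. Hence, if $\Leb(\mathcal E_u)>\rho$, the separated tuples in $\mathcal E_u^K$ have measure at least $(\rho/2)^K$. We will prove that every fixed tuple satisfies
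\begin{equation}\label{tuple}
\mathbb P\big(\eps w\text{ is admissible, and the tuple is separated and lies in }\mathcal E_u^K\big)\le\kappa^K .
\end{equation}
By Fubini's theorem and Markov's inequality, the probability in the proposition is then at most $(2\kappa/\rho)^K\le e^{-K}$, as required.

\subsection{Proof of \eqref{tuple}}
Write $W=\eps w$ and $X=X_W$. The \emph{midpoint} of $z$ is the solution $\zeta$ of $\zeta-\frac12X(\zeta)=z$. With $B=DX(\zeta)\in\mathfrak{sl}(2,\R)$, we have
\begin{equation}\label{step}
F(z)=f(2\zeta-z),\qquad DF(z)=Df(2\zeta-z)\,\mathcal C(B),\qquad \mathcal C(B)=2(I-B/2)^{-1}-I .
\end{equation}

Tile $\T^2$ by squares of side between $\rho/200$ and $\rho/100$. For each $j$, specify the square $Q_j$ containing the midpoint $\zeta^j$ of $z^j$, whether $z^j$ is returning or tangent, and the indices $l,i$ of Definition \ref{def.exc}. In the returning case put $l=0$. There are at most $(Cn^2\rho^{-2})^K$ choices. Fix one, and consider the corresponding part of the event.

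On this event, every point $z^j_s$ with $l\le s<i$ is at distance at least $\rho$ from every $z^{j'}$, unless $(j,s)=(j',0)$. Their midpoints are then at least $\rho/2$ apart. In particular we may assume that the squares $Q_j$ are at least $\rho/3$ apart.

Let $c_j$ be the center of $Q_j$. Take the five monomials of degree $1$ and $2$ in $\zeta-c_j$, restrict them to the disc of radius $\rho/20$ about $c_j$, and convolve with $\chi_\rho$. The resulting functions are supported within $\rho/10$ of $c_j$. Since $\chi$ is even, near $Q_j$ they agree with the monomials up to constants. Apply Lemmas \ref{lem.gauss} and \ref{lem.bump} to these $5K$ functions. Conditionally on $w'$, the parameter $t=(t^1,\dots,t^K)\in(\R^5)^K$ has density at most $(\eps^{-5}\kappa^{-1/2})^K$.

Fix $w'$. If the event does not occur for any $t$, there is nothing to estimate. Otherwise choose one $t$ for which it occurs, and call the corresponding map $\bar F$. Now let $t$ be any parameter in the event. The midpoints of the points $z^j_s$ with $l\le s<i$ and $s\ne0$ avoid all the supports. By \eqref{step} and uniqueness of midpoints, $F$ and $\bar F$ have the same value and derivative at these points.

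We claim that $(\zeta^j,DX(\zeta^j))$ lies in a subset of $Q_j\times\{\|B\|\le1/100\}$ which has measure at most $C\kappa^2$ and does not depend on $t$. We drop the index $j$ and put $\Psi=\bar F^{i-1}\circ f$.

\smallskip\noindent\emph{The returning case.}
Here $|\Psi(2\zeta-z)-z|\le\kappa$. Since $\Psi$ preserves area, this confines $\zeta$ to a set of area $C\kappa^2$.

\smallskip\noindent\emph{The tangent case.}
Here there is a unit vector $v$ with
$$|D\bar F^{\,l}(z)v|\le\kappa,\qquad |D\Psi(2\zeta-z)\,\mathcal C(B)v|\le\kappa .$$
If a matrix in $\SL$ contracts a vector by a factor $C\kappa$, that vector makes an angle $O(\kappa^2)$ with its most contracted direction. So, for fixed $\zeta$, the matrix $\mathcal C(B)$ maps one fixed direction to within $C\kappa^2$ of another fixed direction.

Let $\Omega$ be the rotation by $\pi/2$. The derivative of $\mathcal C$ in the direction $\Omega$ is $(I-B/2)^{-1}\Omega(I-B/2)^{-1}$. This is within $1/50$ of $\Omega$, and $\mathcal C(B)$ is within $1/50$ of $I$. Thus the image of any direction turns monotonically, with speed at least $1/2$, as $B$ moves along $\Omega$. The set of possible $B$ therefore has measure at most $C\kappa^2$. This proves the claim.

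\smallskip
Near $Q_j$ we have $X(\zeta)=X_{w'}(\zeta)+b+B'(\zeta-c_j)$. Here $(b,B')\in\R^2\times\mathfrak{sl}(2,\R)$ is the image of $t^j$ under a fixed linear isomorphism. It is recovered from $(\zeta,B)$ by
$$B'=B-DX_{w'}(\zeta),\qquad b=2(\zeta-z)-X_{w'}(\zeta)-B'(\zeta-c_j).$$
The map $(\zeta,B)\mapsto(\zeta,B')$ has Jacobian $1$. The map $(\zeta,B')\mapsto(b,B')$ has Jacobian $|\det(2I-B)|\le5$. So each $t^j$ is confined to a fixed set of measure $C\kappa^2$.

Since $\eps\ge\rho$, the probability in \eqref{tuple} is at most
$$\big(Cn^2\rho^{-2}\cdot\rho^{-5}\kappa^{-1/2}\cdot\kappa^2\big)^K\le\kappa^K .$$
This completes the proof. \qed

\section{Proof of Proposition \ref{prop.tent}.}

In this section, we show that a high tent forces an exceptional point. Put
$$x_j=(\log m)^{2j}\quad(1\le j\le301),\qquad M=e^{x_{301}} .$$
Then $M^\gamma\le2$.

\subsection{An extremal tent}
Choose $J=[a,b]\subset[0,n]$ with $|J|\ge1$ that maximizes $\tau(J)^{1+\gamma}/|J|$, and put $h=\tau(J)$. If $h\le MU$, then
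$$\tau([0,n])^{1+\gamma}/n\le\Lambda h^\gamma\le2\Lambda U^\gamma,$$
and the proposition follows. We assume $h>MU$ and derive a contradiction.

Suppose that $J_1,J_2,\ldots\subset J$ are non-overlapping and $\tau(J_q)\ge h_q\ge h/M$. By maximality, $|J_q|\ge|J|(h_q/h)^{1+\gamma}\ge|J|h_q/(2h)$. Hence
\begin{equation}\label{pack}
\sum_qh_q\le2h .
\end{equation}

Choose a height function $H$ that realizes $\tau(J)$, normalized to equal $h$ at the top $t_*$ of the tent. The last time before $t_*$ and the first time after $t_*$ at which $H\le0$ must be $a$ and $b$, since otherwise a shorter interval would have tent height $h$. Also $H\le h$ on $J$, since $\tau(J)=h$. Thus
$$-\Lambda\le H(a),H(b)\le0,\qquad 0<H(s)\le h=H(t_*)\quad(a<s<b).$$

\begin{lemma}\label{lem.room}
Let $h/M\le u\le h$. Any family of non-overlapping intervals $[l,i]\subset J$ with $D(l,i)\ge7u$ has at most $8(h/u)(1+\log(h/u))$ members.
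\end{lemma}

\begin{proof}
An \emph{excursion} at level $y\in\{0,u,2u,\dots\}$ is an interval in $J$ with $H\le y$ at its endpoints and $H>y$ in its nonempty interior. Its \emph{order} is $\lfloor(\max H-y)/u\rfloor$. Two excursions are non-overlapping or nested. If they are nested, the one at the higher level has smaller order. So excursions of the same order $k\ge1$ are non-overlapping, and by \eqref{pack} there are at most $2h/(ku)$ of them. Hence there are at most $2(h/u)(1+\log(h/u))$ excursions of positive order.

By Lemma \ref{lem.norm}, $H$ oscillates by at least $3u$ on each member of the family. So the member contains a time with $H\le y$ and a time with $H\ge y+u$, for some level $y$. It therefore contains an endpoint of an excursion of positive order. Each excursion has two endpoints, and each endpoint belongs to at most two members.
\end{proof}

\subsection{A stretch of steady expansion}
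For $s\in[a,t_*]$, put
$$y(s)=\min_{[s,t_*]}H,\qquad \beta(s)=H(s)-y(s)\ge0 .$$
The function $y$ is nondecreasing. By Lemma \ref{lem.norm},
\begin{equation}\label{leg}
\big|D(l,i)-(y(i)-y(l))\big|\le\beta(l)+\beta(i)+\theta,\qquad a\le l\le i\le t_* .
\end{equation}
The function $\beta$ vanishes at $a$ and at $t_*$. If $s<s'$ are consecutive zeros of $\beta$, then $y=H(s')\ge H(s)$ on $(s,s']$. We call $[s,s']$ a \emph{side tent}, with level $H(s')$ and height $\max_{[s,s']}\beta$. Side tents are non-overlapping, and the height of each is at most its value of $\tau$.

Put $R_j=he^{-x_j}$. For $1\le j\le300$, call $Y\in\R$ \emph{$j$-bad} if some side tent with level $y$ and height $\beta>R_{j+1}$ satisfies $|y-Y|\le\min\{R_j,5\beta\}$.

Consider one side tent of height $\beta$. The first $j$ with $R_{j+1}<\beta$ contributes bad levels of measure at most $10\beta$. The later ones contribute at most $\sum2R_j\le4\beta$. Only side tents with $\beta>h/M$ contribute at all. By \eqref{pack}, the measures of the $300$ bad sets add up to at most $28h$. So we can fix $j$ for which the bad set has measure at most $h/10$. From now on,
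$$R=R_j,\qquad u=R_{j+1}\ge h/M>U .$$
If $Y$ is not bad, then
\begin{equation}\label{regular}
\beta(s)\le u+|y(s)-Y|/5\qquad\text{whenever }|y(s)-Y|\le R .
\end{equation}

Some interval of length $R/2$ in $[h/4,3h/4]$ is at most half bad. In this interval choose levels $Y_1<\dots<Y_p$ that are not bad, with
\begin{equation}\label{many}
Y_{q+1}-Y_q\ge1000u,\qquad p\ge R/(8000u).
\end{equation}
For $0<Y\le h$, let $T(Y)$ be the first time $s$ with $y(s)\ge Y$. Then $H(T(Y)-1)<Y$, and so
$$Y\le y(T(Y))\le H(T(Y))\le Y+\Lambda .$$
Define
$$t_q=T(Y_q),\qquad P_q=[t_q,T(Y_q+10u)],\qquad Z_q=[t_q,T(Y_q+100u)].$$
On $Z_q$ we have $Y_q\le y\le Y_q+101u$, and hence $\beta\le22u$. Write $D(I)$ for the value of $D$ at the endpoints of an interval $I$. From \eqref{leg}, \eqref{regular} and Lemma \ref{lem.norm} we obtain
\begin{equation}\label{zones}
D\le17u\ \text{ on }P_q\times P_q,\qquad D\le150u\ \text{ on }Z_q\times Z_q,\qquad D(P_q)\ge9u,\qquad D(Z_q)\ge99u .
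\end{equation}
Moreover, $D(s,s')\ge800u$ if $s$ and $s'$ lie in different intervals $Z_q$.

\begin{lemma}\label{lem.noreturn}
If $s<s'$ lie in $\bigcup_qZ_q$ and $D(s,s')\ge3$, then $|z_s-z_{s'}|>e^{-1600u}$.
\end{lemma}

\begin{proof}
Let $s'\in Z_q$. For $i\in[s,s']$, put $G_i=y(s')-y(i)$ and $\varphi_i=D(s,s')-D(s,i)$. By \eqref{regular} with $Y=Y_q$, we have $\beta(i)\le G_i/5+22u$. Also $\beta(s),\beta(s')\le22u$. So \eqref{leg} gives, for $s\le l\le i\le s'$,
$$|\varphi_i-G_i|\le G_i/5+89u,\qquad D(l,i)\le\tfrac65G_l-\tfrac45G_i+45u .$$
Since $G_l\ge G_i$, it follows that
$$2\varphi_l-\varphi_i-D(l,i)\ge\tfrac25(G_l-G_i)-312u\ge-312u .$$
This is \eqref{steady} for the orbit of $z_s$, at the scale $\lceil312u\rceil\in[U,n\Lambda]$. The lemma follows because $z_s$ is not closing at this scale.
\end{proof}

\subsection{Many copies of the stretch}
Call $s\in J$ a \emph{$q$-twin} if $|z_s-z_{t_q}|\le e^{-3000u}$.

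\begin{lemma}\label{lem.twins}
For each $q$, there are at least $e^{3x_j}$ $q$-twins.
\end{lemma}

\begin{proof}
We have $H(t_q)\ge h/4$ and $H(a),H(b)\le0$. The point $z_{t_q}$ is not tangent at the scale $\lfloor h/(4m)\rfloor\ge U$. So some time $s\in J\setminus\{t_q\}$ satisfies $|z_s-z_{t_q}|\le e^{-V_0}$, where $V_0=h/(8m)$.

Suppose that $s<s'$ in $J$ and $|z_s-z_{s'}|\le e^{-V}$, where $2mU\le V\le h$. The point $z_s$ is not returning at the scale $\lfloor V/m\rfloor$. So there is $s''\in(s,s')$ with $|z_{s''}-z_s|<e^{-\lfloor V/m\rfloor}$. Then $z_{s''}$ is within $e^{-V/(2m)}$ of both $z_s$ and $z_{s'}$.

Let $k$ be the largest integer with $V_0(2m)^{-k}\ge4000u$. Apply the subdivision $k$ times, each time to all pairs of consecutive times obtained so far. We get $2^k+1$ times, one of which is $t_q$, such that consecutive ones give points within $e^{-4000u}$ of each other. Since $ne^{-4000u}\le e^{-3000u}$, all of them are $q$-twins. Finally $h/u=e^{x_{j+1}}$, so for large $m$,
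$$k\ge\frac{x_{j+1}}{\log 2m}-3\ge\frac12x_j\log m,\qquad 2^k\ge e^{3x_j}. \qedhere$$
\end{proof}

To each pair $(q,s)$, where $s$ is a $q$-twin, associate the \emph{copy} $[s,s+|P_q|]$. By Lemma \ref{lem.shadow} and \eqref{zones}, $D\ge7u$ at the endpoints of every copy.

\begin{lemma}\label{lem.disjoint}
Copies associated with different pairs are non-overlapping.
\end{lemma}

\begin{proof}
Otherwise there are pairs $(q,s)\ne(q',s')$ such that $i=s'-s$ satisfies $0\le i<|P_q|$. Apply Lemma \ref{lem.shadow} on $Z_q$ with $V=150u$. It shows that $z_{s'}=F^iz_s$ is within $2e^{150u}e^{-3000u}$ of $z_{t_q+i}$. Hence
$$|z_{t_q+i}-z_{t_{q'}}|\le e^{-2800u}.$$
If $q\ne q'$, this contradicts Lemma \ref{lem.noreturn}.

If $q=q'$, then $i>0$. Lemma \ref{lem.shadow} now gives $|z_{t+i}-z_t|\le2e^{150u}e^{-2800u}$ for all $t\in Z_q$. Let $t'$ be the last element of $t_q+i\Z$ in $Z_q$, and let $t''$ be the right endpoint of $Z_q$. Adding at most $n$ of these inequalities, we obtain $|z_{t'}-z_{t_q}|\le e^{-2600u}$.

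Since $t''-t'<|P_q|$, Lemma \ref{lem.shadow} and \eqref{zones} give $D(t',t'')\le18u$. So $D(t_q,t')\ge99u-18u\ge3$. This again contradicts Lemma \ref{lem.noreturn}.
\end{proof}

All copies start in $J$, so by Lemma \ref{lem.disjoint} all but at most one are contained in $J$. Lemmas \ref{lem.room} and \ref{lem.twins} and \eqref{many} now give
$$\frac R{8000u}\,e^{3x_j}\le1+8\,\frac hu\,(1+x_{j+1}).$$
Since $h/R=e^{x_j}$ and $x_{j+1}\le x_j^2$, this implies $e^{2x_j}\le Cx_j^2$ with an absolute constant $C$. That is false for large $m$, and the proposition is proved. \qed

\section{Proof of Theorem \ref{thm.schr}: Continuity of LE for typical potentials}

In this section the base does not depend on $w$. We may therefore perturb along a whole orbit segment, and close returns play no role.

Let $n$ be a large power of $2$. Put $\Lambda=\log^2n$, $u=n^{1/4}$, $\rho=e^{-u}$, $\kappa=e^{-mu}$ and $K=\lceil e^{u/4}\rceil$. Fix $\alpha\in\T^d$, $v\in\cK$ and $|E|\le n$. Let $\mathcal H_{l,i}(x)$ be the restriction to $[l,i-1]$ of the operator
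$$\psi\mapsto\psi(s+1)+\psi(s-1)+(v+w)(x+s\alpha)\psi(s).$$
Let $\mathcal B$ be the set of $x$ such that $E$ is within $2\kappa$ of the spectrum of $\mathcal H_{l,i}(x)$ for some $0\le l<i\le n$.

Suppose that $\tau([0,n])\ge mu$ along the orbit of $x$. Then there are $l<t<i$ and a solution $\psi$ at energy $E$ such that $(\psi(s),\psi(s-1))$ has norm $1$ at $s=t$ and norm at most $\kappa$ at $s=l,i$. The restriction of $\psi$ to $[l,i-1]$ has norm at least $1$, and its image under $\mathcal H_{l,i}(x)-E$ has norm at most $2\kappa$. Hence $x\in\mathcal B$.

Fix $x^1,\dots,x^K$ whose orbit segments $\{x^j+s\alpha:0\le s\le n\}$ are at distance at least $\rho$ from one another. Let $\phi_j$ be the convolution of $\chi_\rho$ with the indicator function of the $\rho/10$-neighborhood of the $j$th segment. It equals $1$ on that segment and $0$ on the others. Adding $\sum t_j\phi_j$ to the potential shifts every eigenvalue of $\mathcal H_{l,i}(x^j)$ by $t_j$. So the condition $x^j\in\mathcal B$ confines $t_j$ to a set of measure $Cn^3\kappa$. By Lemmas \ref{lem.gauss} and \ref{lem.bump},
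$$\mathbb P(x^1,\dots,x^K\in\mathcal B)\le(Cn^3\kappa^{9/10})^K .$$
If $\Leb(\mathcal B)>\rho^{1/2}$, then such tuples in $\mathcal B^K$ have measure at least $(\rho^{1/2}/2)^K$, because $CKn\rho^d\le\rho^{1/2}/2$. As in Section 5, we conclude that $\mathbb P(\Leb(\mathcal B)>\rho^{1/2})\le e^{-K}$.

Let $\eta\le1$ be a H\"older exponent of $\cK$. Almost surely, for large $n$, the $C^\eta$ norms of all the potentials $v+w$ are at most $n$. When this holds and $\Leb(\mathcal B)\le\rho^{1/2}$, Lemma \ref{lem.cancel} gives
$$L_{n/2}-L_n\le\frac{2mu+\theta}n+\Lambda\rho^{1/2}\le n^{-1/2}.$$
Moreover, $L_{n/2}$ and $L_n$ change by at most $e^{4\Lambda n}(|\alpha-\alpha'|^\eta+\|v-v'\|_\infty+|E-E'|)$ when the parameters change.

The set $\T^d\times\cK\times[-n,n]$ has an $e^{-5\Lambda n/\eta}$-net with at most $\exp(n^C)$ points, and $\exp(n^C)e^{-K}$ is summable in $n$. By the Borel--Cantelli lemma, almost surely $L_{n/2}-L_n\le2n^{-1/2}$ on this whole set for all large dyadic $n$. So the continuous functions $L_n$ converge to $L$, uniformly for bounded $E$. This proves Theorem \ref{thm.schr}. \qed

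\end{document}
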